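\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{thmtools,thm-restate}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\SA}{\mathcal A}
\newcommand{\sT}{\mathsf T}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sM}{\mathsf M}
\newcommand{\sL}{\mathsf L}
\newcommand{\QCA}{\mathrm{QCA}^{\infty}}
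\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{Chiral Quantum Cellular Automata:\\ The Phases, the Spectrum, and the Image of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cobordism hypothesis for invertible phases predicts chiral bosonic phases, without any symmetry, in exactly the spatial dimensions $d=4k-2$. We prove that nontrivial phases exist in all of these dimensions. They are prepared by quantum cellular automata (QCA) with separable on-site Hilbert spaces. The QCA spectrum assigns to every QCA a character of the stable stem $\pi^s_{d+1}$, and for our examples this character is, up to a power of two, the odd part of Adams's $e$-invariant. The group of QCA modulo circuits therefore surjects onto a cyclic group whose order is the odd part of the denominator of $B_{2k}/4k$. We show that the invariant survives evolution by almost local Hamiltonians. We also show that it vanishes on Adams's $\alpha$-family for every QCA with finite-dimensional sites, so no such QCA prepares these phases.
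\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Invertible Phases}
Place a Hilbert space at each point of $\ZZ^d$. A \emph{quantum cellular automaton} (QCA) is an automorphism of the algebra of local observables that enlarges supports by a bounded amount. If $\alpha$ is a QCA and $\omega$ is a pure product state, then $\omega\circ\alpha$ has no correlations beyond a fixed distance, and it is the unique ground state of a commuting projector Hamiltonian. It is also \emph{invertible}: its stack with $\omega\circ\alpha^{-1}$ is prepared from a product state by a finite-depth circuit.

Kitaev conjectured that invertible phases form an $\Omega$-spectrum. Ji and Yang \cite{JY} proved the analogous statement for QCA with finite-dimensional sites, using algebraic $K$-theory. Spectra of invertible phases were constructed by Kubota \cite{Kub25} and by Jones, Sopenko and Thorngren \cite{JST}. The latter authors allow infinite-dimensional sites, and show that QCA then classify the invertible states of zero correlation length.

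These constructions do not say what the homotopy groups are. The expected answer comes from field theory \cite{Kap,FH21}.

\begin{conjecture*}[The cobordism hypothesis]
Bosonic invertible phases without symmetry are classified by the Anderson dual of oriented bordism. In particular, chiral phases exist in dimension $d$ exactly when $d\equiv2\pmod 4$.
\end{conjecture*}

The first chiral phase is the $E_8$ state in dimension two. We know of no published proof that a bosonic invertible state without symmetry is nontrivial in any dimension $d\geq3$. In this paper we construct nontrivial phases in every dimension $d\equiv 2\pmod 4$, and we show that the QCA of \cite{JY} cannot prepare them.

\subsection{Stable Homotopy Theory}
The homotopy groups of a spectrum form a module over the stable stems $\pi^s_*$. A QCA on $\ZZ^d$ has a class in degree $1-d$ of the QCA spectrum. Degree $2$ records the failure of a projective representation to be linear, which is measured in $\RR/\ZZ$. Multiplication by $\pi^s_{d+1}$ joins these two degrees, so each QCA $\alpha$ determines a character
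\[
Z_\alpha\colon\pi^s_{d+1}\longrightarrow\RR/\ZZ .
\]
Since $\pi^s_{d+1}$ is the bordism group of framed manifolds, we call $Z_\alpha$ the \emph{partition function} of $\alpha$.

To make it nonzero, we begin one dimension higher, with an integral symplectic transformation $y$ of a lattice of harmonic oscillators, built from the $E_8$ form. As a QCA, $y$ is a circuit for two unrelated reasons. Because it is integral, it is a classical cellular automaton on tori followed by local phases. Because it is real symplectic, Gaussian circuits bring it arbitrarily close to fixing the vacuum, and an infinite swindle over all length scales removes the remaining error. The two reasons differ by a QCA on $\ZZ^d$. Its partition function is a Toda bracket, which we evaluate in topological $K$-theory.

\subsection{Related Work and a Conjecture}
With finite-dimensional sites, QCA are classified in dimensions one \cite{GNVW} and two \cite{FH20}, and nontrivial examples in dimension three were established in \cite{Yang,KLH}. The three-dimensional examples are expected to prepare the trivial phase \cite{JST}. A four-dimensional candidate for a nontrivial phase appears in \cite{FHH}.

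The results closest to ours concern dimension two. Sopenko \cite{Sop24,Sop25} defined indices of invertible states by permuting copies of the system. In \cite{JST}, the $E_8$ conformal net is shown to give a nontrivial QCA on $\ZZ^2$, so the nontriviality in our case $k=1$ is not new. Section~\ref{sec:finite} also permutes copies, as do these papers and \cite{Yang}.

Several other ideas are borrowed. The delooping in Section~\ref{sec:spectrum} is that of \cite{PW,JY,Lud}, proved here by Wagoner's method \cite{Wag}. The use of $L$-theory to build symplectic QCA is due to Haah \cite{Haah}, and our $2\times2$ matrix is the one used by Mio and Ranicki \cite{MR}. The value of the partition function is what the theory of self-dual fields leads one to expect \cite{HS}.

Our results fall short of the cobordism hypothesis in three ways. The examples use infinite-dimensional sites, we prove no upper bound, and a character of a finite group cannot detect infinite order. We expect the last limitation to come from the method.

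\begin{conjecture*}
The QCA $\xi_k$ of Theorem~\ref{thm:A} has infinite order modulo circuits.
\end{conjecture*}

\subsection{Main Results and Outline}
Let $\QCA_d$ be the group of QCA on $\ZZ^d$ with separable on-site Hilbert spaces, modulo circuits and stabilization. Section~\ref{sec:spectrum} constructs its spectrum and the partition function. Write $e\colon\pi^s_{4k-1}\to\QQ/\ZZ$ for Adams's complex $e$-invariant, and $m_k$ for the odd part of the denominator of $B_{2k}/4k$. Thus
\[
m_1,m_2,m_3,\ldots=3,\ 15,\ 63,\ 15,\ 33,\ 4095,\ \ldots,
\]
and $3$ divides every $m_k$. Sections~\ref{sec:oscillators}--\ref{sec:chiral} prove our main result.

\begin{restatable}{introthm}{thmA}\label{thm:A}
For every $k\geq1$ there is a QCA $\xi_k$ on $\ZZ^{4k-2}$ such that
\[
Z_{\xi_k}(\theta)=2^{8k-6}\,e(\theta)\qquad\text{for all }\theta\in\pi^s_{4k-1}\text{ of odd order.}
\]
Consequently, there is a homomorphism $\QCA_{4k-2}\to\ZZ/m_k$ that sends $\xi_k$ to a generator.
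\end{restatable}

Two states lie in the same \emph{phase} if, after stacking with pure product states, they are related by a finite-time evolution under a bounded, almost local interaction. This relation is a priori much coarser than circuit equivalence. In Section~\ref{sec:swindle} we show that it loses no information.

\begin{restatable}{introthm}{thmB}\label{thm:B}
Let $d\geq1$. Two QCA on $\ZZ^d$ prepare states in the same phase if and only if they have the same class in $\QCA_d$.
\end{restatable}

Section~\ref{sec:finite} turns to the QCA of \cite{JY}. For an odd prime $p$, Adams \cite{Adams} constructed elements $a_j\in\pi^s_{2j(p-1)-1}$ of order $p$ with $e(a_j)=-1/p$. They are usually called $\alpha_j$.

\begin{restatable}{introthm}{thmC}\label{thm:C}
Let $p$ be an odd prime, $j\geq1$, and $d=2j(p-1)-2$. Every QCA $\alpha$ on $\ZZ^d$ with finite-dimensional sites satisfies $Z_\alpha(a_j)=0$.
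\end{restatable}

An odd prime $p$ divides $m_k$ exactly when $p-1$ divides $2k$. The three theorems therefore combine as follows.

\begin{introcor}
Let $d=4k-2$ and let $\omega$ be a pure product state. The invertible states $\omega\circ\xi_k^n$, $0\leq n<m_k$, lie in distinct phases. If the phase of $\omega\circ\xi_k^n$ contains a state prepared by a QCA with finite-dimensional sites, then every prime factor of $m_k$ divides $n$.
\end{introcor}

In particular, with phases understood as above, the homomorphism from QCA to invertible phases considered in \cite[\S1.1]{JY} fails to be surjective in every dimension $d\equiv2\pmod4$. Appendix~\ref{sec:LR} contains a locality estimate used for Theorem~\ref{thm:B}.

\medskip
\noindent\textbf{Conventions and Notations.}
Lattices carry the $\ell^\infty$-metric. Hilbert spaces are separable, and states are normal on each bounded region. A \emph{half-space} is a set on which one coordinate is bounded above or bounded below. We write $O(L^{-\infty})$ for a quantity that is $O(L^{-n})$ for every $n$.

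\section{The Spectrum of a Local Theory}\label{sec:spectrum}

We need to compare several kinds of lattice automorphisms, so we first isolate what is needed to build a spectrum.

\subsection{Local Theories}
Fix a set of \emph{types}. A \emph{system} on $X\subseteq\ZZ^n$ is a set $\Lambda$ of \emph{modes}, each with a type and a position in $X$, with finitely many modes at each position. A \emph{relabeling} is a type-preserving bijection of systems that moves positions by a bounded distance. For a subsystem $\Lambda_1$, let $\Lambda_1^{+r}$ consist of the modes within distance $r$ of it.

\begin{defn}
A \emph{local theory} $\sT$ assigns a group $\sT(\Lambda)$ to each system, functorially in inclusions and relabelings, subject to the following conditions.
\begin{enumerate}
\item[(L1)] Inclusions induce injections, and $\sT(\Lambda_1)\cap\sT(\Lambda_2)=\sT(\Lambda_1\cap\Lambda_2)$. These two subgroups commute if $\Lambda_1$ and $\Lambda_2$ are disjoint. Elements of $\sT(\Lambda_1)$ are said to be \emph{supported} in $\Lambda_1$.
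\item[(L2)] The relabelings of $\Lambda$ onto itself give elements of $\sT(\Lambda)$, compatibly with inclusions, and they act by conjugation.
\item[(L3)] Each $g\in\sT(\Lambda)$ has a \emph{spread} $r$: inside any system containing $\Lambda$, we have $g\,\sT(\Lambda_1)\,g^{-1}\subseteq\sT(\Lambda_1^{+r})$ for all $\Lambda_1$.
\item[(L4)] If disjoint translates $\Lambda_0,\Lambda_1,\ldots$ of $\Lambda$ form a system, there is a diagonal homomorphism $\sT(\Lambda)\to\sT(\bigsqcup_j\Lambda_j)$. It is compatible with relabelings, with inclusions, and with splitting off $\Lambda_0$.
\end{enumerate}
A \emph{morphism} of theories consists of a map of types and homomorphisms that respect this structure.
\end{defn}

Each theory below consists of bounded-range automorphisms of a product structure, for which these conditions are immediate.

\begin{exmp}
In the theory $\sQ$, a type is a Hilbert space. For finite $F$ put $H_F=\bigotimes_{i\in F}H_i$ and $\SA(F)=B(H_F)$, and let $\SA(\Lambda)$ be the union of these algebras over $F\subseteq\Lambda$. The group $\sQ(\Lambda)$ consists of the $*$-automorphisms $\alpha$ such that, for some $r$, both $\alpha$ and $\alpha^{-1}$ restrict to normal maps $\SA(F)\to\SA(F^{+r})$ for all finite $F$. These are the QCA of \cite{JST}. Allowing only finite-dimensional types gives a subtheory $\sF$, whose elements are the $*$-QCA of \cite[\S5]{JY}.
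\end{exmp}

Let $\sT(X)$ be the filtered union of the groups $\sT(\Lambda)$ over the systems on $X$, taken inside a fixed large set of modes. The groups $\sT(\Lambda)$ and the relabelings generate a groupoid, which is symmetric monoidal under disjoint union. Let $K(X)$ be its connective $K$-theory spectrum, and $K(X)_0$ the identity component of its infinite loop space. The natural map
\begin{equation}\label{eq:plus}
B\sT(X)\longrightarrow K(X)_0
\end{equation}
is the plus construction at the commutator subgroup. This is proved for finite-dimensional QCA in \cite[\S3.2]{JY}, by an argument that uses only the symmetric monoidal structure; see also \cite{RW}. In particular $K_1(X)=\sT(X)^{\mathrm{ab}}$. We write $[g]$ for the class of $g$ in this group.

\subsection{Delooping}
Let $X=\ZZ^n$. Stacking all the outward translates of a system on $X\times\ZZ_{\geq0}$ defines, by (L4), a symmetric monoidal functor $S$ with $S\cong\id\sqcup S$. Hence $K(X\times\ZZ_{\geq0})$ is contractible, and likewise $K(X\times\ZZ_{\leq0})$. The square formed by $X$, these two half-spaces and $X\times\ZZ$ thus gives a map $\Sigma K(X)\to K(X\times\ZZ)$. The \emph{spectrum of the theory} is
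\[
\mathbf T=\operatorname*{colim}_n\Sigma^{-n}K(\ZZ^n).
\]
It is functorial in $\sT$. We use the corresponding bold letter for the spectrum of each theory.

\begin{prop}\label{prop:deloop}
The commutator subgroup of $\sT(X\times\ZZ)$ is generated by the elements supported in half-spaces. The map $K_i(X)\to K_{i+1}(X\times\ZZ)$ is an isomorphism for $i\geq1$. Consequently,
\[
\pi_{1-d}\mathbf T=\sT(\ZZ^d)^{\mathrm{ab}}\quad(d\geq0),\qquad\pi_2\mathbf T=K_2(*).
\]
\end{prop}

\begin{proof}
Put $G=\sT(X\times\ZZ)$. Let $G_+$ and $G_-$ consist of the elements on whose support the last coordinate is bounded below and above, respectively. These subgroups are normal by (L3). By (L1), their intersection $G_b$ consists of the elements supported in a slab.

Every system on a slab has a relabeling onto $X$. So the groupoid of a slab is equivalent to that of $X$, and \eqref{eq:plus} extends to a homology isomorphism $BG_b\to K(X)_0$. In the same way, $G_+$ and $G_-$ are acyclic, and hence perfect.

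Let $g,h\in\sT(\Lambda)$, and let $s$ exchange $\Lambda$ with a fresh copy at the same positions. Then $s$ lies in $G'=G_+G_-$, and $shs^{-1}$ commutes with $g$. So $G/G'$ is abelian, and $G'=[G,G]$. The same holds for any coordinate, which proves the first claim.

Next, $G$ acts trivially on $H_*(G_b)$. Indeed, take $g\in G$ and finitely many $h_i\in G_b$, all supported in a system $\Lambda_1$ inside a slab. Let $s\in G_b$ exchange $\Lambda_1$ with a copy disjoint from the support of $g$. Then $gh_ig^{-1}=\gamma h_i\gamma^{-1}$, where $\gamma=gs^{-1}g^{-1}s\in G_b$.

Put $\Gamma=G_+/G_b=G'/G_-$, and let $Y=(BG')^+$ be the universal cover of $K(X\times\ZZ)_0$. The map $BG'\to B\Gamma$ has acyclic fiber $BG_-$, so $Y\simeq B\Gamma^+$. The fibration $BG_b\to BG_+\to B\Gamma$ therefore maps to the path fibration $\Omega Y\to PY\to Y$. Since $BG_-$ maps to the base point of $B\Gamma$, the map on fibers is the one induced by the square above. The maps on bases and on total spaces are homology isomorphisms, and in both fibrations the fundamental group of the base acts trivially on the homology of the fiber. By Zeeman's comparison theorem, $BG_b\to\Omega Y$ is a homology isomorphism; compare \cite[Lemma~3.1]{Wag}. So $K(X)_0\to\Omega Y$ is a homology isomorphism of connected $H$-spaces, and hence an equivalence.
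\end{proof}

\begin{remark}\label{rmk:regroup}
For $\sQ$ and $d\geq1$, the commutator subgroup is the group of circuits. A layer of gates is a product of two elements supported in half-spaces. Conversely, the proof shows that commutators lie in the normal closure of on-site swaps, and a conjugate of such a swap is a product of commuting local gates. Thus $\pi_{1-d}\mathbf Q=\QCA_d$.

We may also regroup the modes at each site without changing a class. If $\beta$ is an on-site isomorphism from $\Lambda$ to $\Lambda'$, then $\beta$ and $\beta^{-1}$ together form an automorphism of $\Lambda\sqcup\Lambda'$, which conjugates $g$ to $\beta g\beta^{-1}$.
\end{remark}

\subsection{The Partition Function}
For finite $F$ we have $\sQ(F)=PU(H_F)$. The unitary groups $U(H_F)$ assemble to a central extension of $\sQ(*)$ by $\RR/\ZZ$. Evaluating its class defines the \emph{anomaly}
\[
\mathrm{an}\colon\pi_2\mathbf Q\longrightarrow H_2(\sQ(*))\longrightarrow\RR/\ZZ .
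\]

\begin{defn}
The \emph{partition function} of a QCA $\alpha$ on $\ZZ^d$ is
\[
Z_\alpha(\theta)=\mathrm{an}(\theta\cdot[\alpha]),\qquad\theta\in\pi^s_{d+1}.
\]
It is additive in $\theta$ and in $[\alpha]\in\QCA_d$.
\end{defn}

Morphisms into $\sQ$ can be specified on finite systems.

\begin{lemma}\label{lem:quantize}
Suppose that each type of $\sT$ is given a Hilbert space. Suppose also that we have homomorphisms $\sT(F)\to PU(H_F)$ for finite $F$, compatible with inclusions and relabelings. These extend to a morphism $\sT\to\sQ$, naturally in $\sT$.
\end{lemma}

\begin{proof}
Let $g\in\sT(\Lambda)$ have spread $r$, and let $F\subseteq\Lambda$ be finite. Call a finitely supported $\gamma$ a \emph{truncation} of $g$ to $F$ if $g^{-1}\gamma$ is supported away from $F$. If $s$ exchanges $F$ with a fresh copy $F'$, then $gsg^{-1}s$ is a truncation. For $a\in\SA(F)$ put $\alpha_g(a)=\gamma a\gamma^{-1}$.

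Two truncations differ by an element supported away from $F$, so $\alpha_g(a)$ is well defined. It lies in $\SA(F^{+r}\cup F')$ for every choice of $F'$, and hence in $\SA(F^{+r})$. Finally, let $\gamma_h$ be a truncation of $h$ to $F$, and let $\gamma_g$ be a truncation of $g$ to a finite set containing $F$ and the support of $\gamma_h$. Then $\gamma_g\gamma_h$ is a truncation of $gh$ to $F$. So $\alpha_{gh}=\alpha_g\alpha_h$.
\end{proof}

\section{Three Theories of Oscillators}\label{sec:oscillators}

\subsection{The Gaussian Theory}
A type of $\sG$ is a complex Hilbert space $V$, with the real symplectic form $\{v,v'\}=\operatorname{Im}\langle v,v'\rangle$. The type $\CC=\RR^2$ is called an \emph{oscillator}. The group $\sG(\Lambda)$ consists of the real-linear symplectic automorphisms of the algebraic sum $\bigoplus_{i\in\Lambda}V_i$ that have finite propagation, and each of whose blocks $V_i\to V_{i'}$ is bounded with Hilbert--Schmidt antilinear part.

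The bosonic Fock space of $V$ carries Weyl operators with
\[
W(v)W(v')=e^{\pi i\{v,v'\}}W(v+v').
\]
For finite $F$, Shale's theorem \cite{Shale} implements each $g\in\sG(F)$ by a unitary $U_g$ with $U_gW(v)U_g^{-1}=W(gv)$, unique up to a phase. Lemma~\ref{lem:quantize} then gives a morphism $\sG\to\sQ$.

\begin{lemma}\label{lem:kappa}
The anomaly on $\pi_2\mathbf G$ lifts to a homomorphism $\kappa\colon\pi_2\mathbf G\to\RR$. It is given by a class in $H^2(\sG(*);\RR)$ whose restriction to $Sp(2n,\RR)$ is $\pm\frac12c_1$. Here $c_1$ is pulled back from $BSp(2n,\RR)^{\mathrm{top}}\simeq BU(n)$.
\end{lemma}

\begin{proof}
We use the description of the Fock representation in \cite[\S5]{Segal}. The group $\sG(F)$ acts continuously on the convex set of symmetric Hilbert--Schmidt operators $D$ of norm less than one. There are Gaussian vectors $\epsilon_D$, with $\epsilon_0$ the vacuum, such that $U_g\epsilon_D\in\CC\,\epsilon_{gD}$ and
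\[
\langle\epsilon_D,\epsilon_{D'}\rangle=\det(1-\bar DD')^{-1/2}\neq0 .
\]
By convexity, the product $\langle\epsilon_{D_0},\epsilon_{D_1}\rangle\langle\epsilon_{D_1},\epsilon_{D_2}\rangle\langle\epsilon_{D_2},\epsilon_{D_0}\rangle$ has a unique continuous argument $2\pi b(D_0,D_1,D_2)$ that vanishes on the diagonal. By uniqueness, $b$ is invariant, satisfies the cocycle identity, and is compatible with adding modes.

If the $U_g$ are normalized to have positive vacuum expectation, their multiplier is $\exp 2\pi i\,b(0,g0,gh0)$, up to a sign in the exponent. So $\pm b$ lifts the anomaly. In finite dimensions, the same construction with the exponent $-1$ in place of $-1/2$ gives the standard area cocycle of the Siegel disk, which represents $\pm c_1$ \cite{Dupont}.
\end{proof}

\subsection{The Monomial Theory}
A type of $\sM$ is a standard Borel probability space $T$ with a base point. Let $T^{(\Lambda)}\subseteq\prod_{i\in\Lambda}T_i$ be the set of configurations that are at the base point in all but finitely many modes. The group $\sM(\Lambda)$ consists of the transformations
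\[
(t,z)\longmapsto(\varphi(t),f(t)z)\qquad\text{of }T^{(\Lambda)}\times U(1)
\]
of the following form. The map $\varphi$ is a measure-preserving Borel bijection of $\prod_iT_i$ that fixes the base configuration. Each coordinate of $\varphi^{\pm1}(t)$ depends only on the modes within a fixed distance. The phase is a product $f=\prod_xf_x$ over lattice points $x$. Each $f_x$ is a $U(1)$-valued Borel function of the modes within a fixed distance of $x$, equal to $1$ at the base configuration. All of these functions are defined everywhere, not merely almost everywhere.

For finite $F$, the formula $(U\psi)(\varphi(t))=f(t)\psi(t)$ defines a linear representation of $\sM(F)$ on $\bigotimes_iL^2(T_i)$. It gives a morphism $\sM\to\sQ$.

\begin{lemma}\label{lem:monomial}
The anomaly vanishes on $\pi_2\mathbf M$, and $\sM(\ZZ^d)^{\mathrm{ab}}=0$ for $d\geq1$.
\end{lemma}

\begin{proof}
The first claim holds because the representations are linear. For the second, write $(\varphi,f)=(\varphi,1)(\id,f)$. The last factor is a product of two elements supported in half-spaces. The first factor has an infinite power $\varphi^\infty$, acting on modes of type $T_i^{\mathbb N}$. After regrouping, $\varphi\times\varphi^\infty=\varphi^\infty$, so $[(\varphi,1)]=0$.
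\end{proof}

\subsection{The Integral Theory}
The only type of $\sL$ is the oscillator. Write a finitely supported vector as $v=(a,b)$, so that $\{v,v'\}=a\cdot b'-b\cdot a'$, and put $q(v)=a\cdot b$. The group $\sL(\Lambda)$ consists of the integer symplectic matrices of finite propagation that are bounded on $\ell^2$ and preserve $q$ modulo $2$ on integer vectors. There is an evident morphism $\sL\to\sG$.

The group $\sL(*)$ is the stable theta subgroup of $Sp(\ZZ)$. Its abelianization is $\ZZ/4$ \cite{GRW}, so
\begin{equation}\label{eq:pi1}
\pi_1\mathbf L\cong\ZZ/4 .
\end{equation}

\begin{prop}\label{prop:square}
There is a morphism $\sL\to\sM$ giving a commutative square of theories, and hence of spectra:
\[
\begin{tikzcd}
\mathbf L\ar[r]\ar[d]&\mathbf G\ar[d]\\
\mathbf M\ar[r]&\mathbf Q.
\end{tikzcd}
\]
\end{prop}

\begin{proof}
Let $\mathcal H$ be the Heisenberg group of the elements $zW(v)$, with $z\in U(1)$ and $v$ finitely supported. The elements $(-1)^{q(m)}W(m)$ with $m$ integral form a subgroup $\mathcal H_\ZZ$. Each $g\in\sL(\Lambda)$ acts on $\mathcal H$ and preserves $\mathcal H_\ZZ$.

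Take $T=\RR^2/\ZZ^2$, based at $0$. Lifting each coordinate to $[0,1)$ gives a section $t\mapsto\tilde t$, and identifies $\mathcal H/\mathcal H_\ZZ$ with $T^{(\Lambda)}\times U(1)$. With $m=g\tilde t-\widetilde{gt}$, the action of $g$ becomes
\[
\varphi(t)=gt,\qquad f(t)=(-1)^{q(m)}e^{-\pi i\{\widetilde{gt},\,m\}}.
\]
This is an element of $\sM(\Lambda)$, which defines the morphism.

For finite $F$, left translation by $\mathcal H$ on $\mathcal H/\mathcal H_\ZZ$ gives the lattice model of the irreducible Weyl representation, on $\bigotimes_FL^2(T)$ \cite[\S1.10]{Folland}. Use this model to identify the Fock space of one oscillator with $L^2(T)$. The unitary attached to $(\varphi,f)$ conjugates $W(v)$ to $W(gv)$, so it equals $U_g$ up to a phase. The square therefore commutes on finite systems, and by Lemma~\ref{lem:quantize} on all systems.
\end{proof}

\section{The Renormalization Swindle}\label{sec:swindle}

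An automorphism that fixes a product vacuum has an infinite tensor power, so its class is zero. We now show that it is enough to fix the vacuum asymptotically, across length scales. In this section $d\geq1$.

\subsection{Small Sequences}
Let $\sT$ be $\sQ$ or $\sG$, and fix a system $\Lambda$ on $\ZZ^d$. For $\sQ$, fix also a pure product state $\omega$ with on-site vectors $\Omega$. For $\sG$, assume that $\Lambda$ has $N$ oscillators at each site.

\begin{defn}
A sequence $g_0,g_1,\ldots\in\sT(\Lambda)$ of spread $O(2^j)$ is \emph{small} if the following holds.
\begin{itemize}
\item For $\sQ$: for every $C$, the states $\omega\circ g_j$ and $\omega$ differ in norm by $O(2^{-j\infty})$, uniformly over all cubes of side $C2^j$.
\item For $\sG$: the operator norms $\|g_j\|$ are bounded, and the antilinear part of $g_j$ has operator norm $O(2^{-j\infty})$.
\end{itemize}
\end{defn}

Products and inverses of small sequences are small.

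\begin{lemma}\label{lem:swindle}
Let $(g_j)$, $(e_j^+)$ and $(e_j^-)$ be small sequences with $g_{j+1}=e_j^+e_j^-g_j$. Suppose that, for some $C$, each $e_j^\pm$ is supported in $\{\pm x_1\geq-C2^j\}$. Then $[g_0]=0$.
\end{lemma}

\begin{proof}
Let $\rho(x)=\lfloor x/2\rfloor$, taken in each coordinate. Write $\rho_*g$ for $g$ with the positions of its modes moved by $\rho$.

\smallskip\noindent\textbf{Step 1: Infinite stacks.}
If $(g_j)$ is small, the elements $\rho^j_*g_j$ have uniformly bounded spread. We claim that their stack $\bigsqcup_j\rho^j_*g_j$ is an element of $\sT(\ZZ^d)$, on a system with one mode at each site.

For $\sG$, the mode at $x$ is the Hilbert direct sum, over $j$, of the $N2^{jd}$ oscillators of $\rho^j_*\Lambda$ at $x$. The blocks of the stack are bounded. The $j$-th summand contributes $2^{jd}O(2^{-j\infty})$ to the squared Hilbert--Schmidt norm of the antilinear part of a block, and this is summable.

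For $\sQ$, the mode at $x$ is the infinite tensor product, over $j$, of the modes of $\rho^j_*\Lambda$ at $x$, formed with respect to the vectors $\Omega$. Fix a finite set $F$ of sites. Let $F_j\subseteq\Lambda$ consist of the modes that $\rho^j$ moves into $F$, and let $s_j$ be the unitary exchanging $F_j$ with a fresh copy. The unitary
\[
U_j=(g_j\otimes\id)(s_j)\cdot s_j
\]
implements $g_j$ on $\SA(F_j)$, and it is supported near $F$ after rescaling. Its vacuum expectation is $\omega(g_j(P_j))=1-O(2^{-j\infty})$, where $P_j$ is the vacuum projection of $F_j$. By von Neumann's criterion \cite{vN}, $\bigotimes_jU_j$ is a unitary on the infinite tensor product. So the stack extends normally to the full algebra of $F$, with bounded spread. The same applies to its inverse.

\smallskip\noindent\textbf{Step 2: Rescaling preserves classes.}
Suppose that two automorphisms agree on all the modes in a half-space. Their quotient fixes those modes, so it is supported in the opposite half-space. By Proposition~\ref{prop:deloop}, the two have the same class.

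Now let $\rho_1$ halve the first coordinate, and let $\rho_1'$ halve it only where it is nonnegative. Put $g$ and $\rho'_{1*}g$ on a common system by sharing the modes with $x_1<0$. They agree far to the left. In the same way, $\rho'_{1*}g$ and $\rho_{1*}g$ agree far to the right. So $[\rho_{1*}g]=[g]$. Repeating this for each coordinate gives $[\rho_*g]=[g]$.

\smallskip\noindent\textbf{Step 3: The swindle.}
Put
\[
h=\bigsqcup_{j\geq0}\rho_*^jg_j,\qquad h'=\bigsqcup_{j\geq0}\rho_*^{j+1}g_{j+1},\qquad E^\pm=\bigsqcup_{j\geq0}\rho_*^{j+1}e_j^\pm .
\]
Up to regrouping modes, $h=g_0\sqcup h'$ and $h'=E^+E^-\rho_*h$. Each $E^\pm$ is supported in a half-space. Hence $[h']=[\rho_*h]=[h]=[g_0]+[h']$.
\end{proof}

\subsection{Symplectic Transformations}

\begin{prop}\label{prop:gaussian}
Let $g$ be a translation-invariant real symplectic transformation of finite propagation, acting on $N$ oscillators at each site of $\ZZ^d$. Then $[g]=0$ in $\sG(\ZZ^d)^{\mathrm{ab}}$.
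\end{prop}

\begin{proof}
For a real symmetric operator $S$, the matrices $u(S)=\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$ and $l(S)=\left(\begin{smallmatrix}1&0\\S&1\end{smallmatrix}\right)$ are symplectic. If $S$ has finite propagation, each is a product of two elements supported in half-spaces, and so has class zero.

Write $gg^T=\left(\begin{smallmatrix}A&B\\B^T&D\end{smallmatrix}\right)$. This matrix is positive and symplectic. So $A$ is positive and invertible, $A^{-1}B$ is symmetric, and $D=A^{-1}+A^{-1}B^2$. Put
\[
c=l(A^{-1}B)\,u(A^{1/2})\,l(-A^{-1/2})\,u(A^{1/2}).
\]
Direct multiplication gives $cc^T=gg^T$. Therefore $c^{-1}g$ is orthogonal and symplectic, which means that it is complex linear.

The four symmetric operators $S_1,\dots,S_4$ appearing in $c$ have real-analytic symbols, so their matrix entries decay exponentially. Let $S_i^{(j)}$ be the truncation of $S_i$ to propagation $2^j$. Let $c_j$ be the product above with $S_i^{(j)}$ in place of $S_i$. Then $\|c_j^{\pm1}-c^{\pm1}\|=O(2^{-j\infty})$, so the sequence $g_j=c_j^{-1}g$ is small.

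Let $\Pi$ be the projection onto $\{x_1\geq0\}$. Let $c_j'$ be the product formed with the operators $S_i^{(j+1)}+\Pi(S_i^{(j)}-S_i^{(j+1)})\Pi$. Then $e_j^+=c_{j+1}^{-1}c_j'$ and $e_j^-=(c'_j)^{-1}c_j$ satisfy the hypotheses of Lemma~\ref{lem:swindle}. Hence $[g]=[g_0]=0$.
\end{proof}

\subsection{Phases}
An \emph{almost local interaction} $\Phi$ assigns to each finite set $Y\subseteq\ZZ^d$ a bounded self-adjoint operator $\Phi(Y,t)$ supported in $Y$. We require it to be piecewise norm-continuous in $t\in[0,1]$, and to satisfy
\[
\sup_{t,x}\ \sum_{Y\ni x}\|\Phi(Y,t)\|\,(1+\operatorname{diam}Y)^n<\infty\qquad\text{for every }n.
\]
Its time-one evolution is an automorphism $\beta^\Phi$ of the norm closure of $\SA(\Lambda)$ \cite{NSY}. Every circuit is of this form. These are the evolutions used to define phases in the introduction.

\thmB*

\begin{proof}
Any two pure product states on a system differ by on-site unitaries, so we may fix one such state $\omega$. QCA with the same class differ stably by a circuit, so they prepare the same phase.

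Conversely, suppose that $\omega\circ\alpha=\omega\circ\alpha'\circ\beta^\Phi$ after stabilization. The automorphism $\alpha'\beta^\Phi\alpha'^{-1}$ is generated by the almost local interaction $\alpha'(\Phi)$. Replacing $\alpha$ by $\alpha\alpha'^{-1}$, we may assume that $\omega\circ\alpha=\omega\circ\beta^\Phi$, and we must show that $[\alpha]=0$.

Let $\Phi^+$ consist of the terms of $\Phi$ supported in $\{x_1\geq0\}$. Let $c_j$ and $c_j^+$ be the circuits that Lemma~\ref{lem:LR} attaches to $\Phi$ and $\Phi^+$ at the scale $L=2^j$. Put
\[
g_j=c_j\alpha^{-1},\qquad e_j^+=c_{j+1}^+(c_j^+)^{-1},\qquad e_j^-=(e_j^+)^{-1}c_{j+1}c_j^{-1}.
\]
We have $\omega\circ g_j^{-1}=\omega\circ\beta^\Phi c_j^{-1}$, so $(g_j)$ is small by Lemma~\ref{lem:LR}(3). The same estimate shows that each $e_j^\pm$ is within $O(2^{-j\infty})$ of the identity on cubes of side $C2^j$. By Lemma~\ref{lem:LR}(2), these automorphisms have the required supports. Lemma~\ref{lem:swindle} now gives $-[\alpha]=[g_0]=0$.
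\end{proof}

\section{Chiral QCA and the $e$-Invariant}\label{sec:chiral}

\subsection{Comparison with Topological $K$-Theory}
Given a system of oscillators, consider the norm closure of the bounded real operators of finite propagation on its $\ell^2$-space. By polar decomposition, the symplectic group of this algebra retracts onto its unitary subgroup. The inclusion of $\sL(\Lambda)$ therefore gives a map from the $K$-theory spectrum of $\sL$ on $X$ to the topological $K$-theory spectrum of the complex Roe algebra $C^*X$. This map is natural for inclusions of subsets of lattices.

Topological $K$-theory of Roe algebras vanishes on half-spaces. Its Mayer--Vietoris squares identify $K^{\mathrm{top}}(C^*\ZZ^n)$ with $\Sigma^nKU$ \cite{HRY,BE}. These are the squares used in Section~\ref{sec:spectrum}, so we obtain a map of spectra
\[
\tau\colon\mathbf L\longrightarrow KU .
\]
We use two facts about it.
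\begin{enumerate}
\item On $\pi_2$, it is evaluation of the class $c_1$ of Lemma~\ref{lem:kappa}. This holds by construction.
\item Let $g\in\sL(\ZZ^n)$ be translation invariant, with $n$ odd. Then $\tau[g]\in\pi_{1-n}KU=\ZZ$ is, up to sign, the top odd Chern number of the unitary part of the symbol of $g$. This is the usual formula for the Roe algebra class of a periodic unitary \cite{Kub17,EM}.
\end{enumerate}

\subsection{A Symplectic Matrix from $E_8$}
On Laurent polynomial matrices, $*$ denotes transposition combined with $z_i\mapsto\bar z_i=z_i^{-1}$. An invertible hermitian matrix splits the trivial bundle over the torus into a positive and a negative subbundle. Its \emph{signature class} is their difference in $K$-theory. This class is multiplicative under tensor products.

\begin{lemma}\label{lem:E8}
There is a matrix $\nu$ over $\ZZ[z_1^{\pm1},z_2^{\pm1}]$ such that $\lambda=\nu-\nu^*$ is invertible, and the signature class of $i\lambda$ has rank $0$ and Chern number $\pm16$.
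\end{lemma}

\begin{proof}
Write the Gram matrix of $E_8$ as $E=\psi+\psi^T$, with $\psi$ integral. Following \cite{MR}, put
\[
A=\begin{pmatrix}1-z_1&z_1z_2-z_1-z_2\\1&1-z_2\end{pmatrix},\qquad v=\begin{pmatrix}1-z_1\\1-\bar z_2\end{pmatrix},\qquad\nu=\psi\otimes A .
\]
Then $\det A=1$ and $A+A^*=vv^*$. Since
\[
1=\det(-A^*)=\det(A-vv^*)=1-v^*A^{-1}v,
\]
the matrix $A^{-1}vv^*$ has square zero. Hence
\[
\lambda=(E\otimes A)\bigl(1-E^{-1}\psi^T\otimes A^{-1}vv^*\bigr)
\]
is invertible. This argument applies to every real $\psi$ with $\psi+\psi^T=E$. Moving $\psi$ linearly to $E/2$ deforms $i\lambda$ to $\frac12E\otimes i(A-A^*)$. As $E$ is positive of rank $8$, it remains to show that the positive line bundle of $i(A-A^*)$ has Chern number $\pm1$.

Put $z_j=e^{i\vartheta_j}$ and $b=z_1z_2-z_1-z_2-1$. Then
\[
i(A-A^*)=\begin{pmatrix}2\sin\vartheta_1&ib\\-i\bar b&2\sin\vartheta_2\end{pmatrix},\qquad|b|^2=4+4\sin\vartheta_1\sin\vartheta_2 .
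\]
The Chern number is, up to sign, the degree of the map to $S^2$ obtained by normalizing $(b,\sin\vartheta_1-\sin\vartheta_2)$. The function $b$ vanishes only at $(z_1,z_2)=(i,-i)$ and $(-i,i)$, and the last coordinate is positive only at the first of these points. There the partial derivatives of $b$ are $1+i$ and $-1+i$, which are independent over $\RR$. So the degree is $\pm1$.
\end{proof}

\begin{prop}\label{prop:y}
For each $k\geq1$ there is a translation-invariant $y\in\sL(\ZZ^{4k-1})$ with $\tau[y]=\pm2^{8k-5}$.
\end{prop}

\begin{proof}
Let $\lambda_k$ be the tensor product of $2k-1$ copies of $\lambda$, in separate pairs of variables $z_1,\dots,z_{4k-2}$. It is invertible. It equals $\nu_k-\nu_k^*$, where $\nu_k$ is obtained by replacing the first factor by $\nu$. The signature class of $i\lambda_k$ has top Chern character $\pm16^{2k-1}$. The positive and negative subbundles add up to a trivial bundle, so each has top Chern character $\pm2^{8k-5}$.

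Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\iota=\left(\begin{smallmatrix}1\\ \nu_k\end{smallmatrix}\right)$, so that $\iota^*J\iota=\lambda_k$. Then $P=\iota\lambda_k^{-1}\iota^*J$ is an integral idempotent with $P^*J=JP$. With a new variable $z$, put
\[
y=(1-P)+zP .
\]
This matrix is symplectic. The image and the kernel of $P$ are translation invariant and symplectically orthogonal, and $q(v+v')\equiv q(v)+q(v')+\{v,v'\}\pmod2$. So $y$ preserves $q$ modulo $2$, and $y\in\sL(\ZZ^{4k-1})$.

The symbol of $y$ preserves the hermitian form $iJ$. Over the torus, split the image of $P$ orthogonally into definite subbundles $V_+\oplus V_-$, and split its kernel into $V_+'\oplus V'_-$. Maximal positive subspaces form a contractible space, so $V_+\oplus V'_+$ is homotopic to the standard positive subbundle, and likewise for $V_-\oplus V'_-$. The symbol acts by $z$ on $V_\pm$ and trivially on $V'_\pm$. The class of its unitary part is therefore the product of $[z]$ with $[V_+]$ or $[V_-]$, depending on sign conventions. Since $V_\pm$ are the definite subbundles of $i\lambda_k$, the top odd Chern number is $\pm2^{8k-5}$.
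\end{proof}

\subsection{The Toda Bracket}

\thmA*

\begin{proof}
Put $n=2-4k$, and regard the element of Proposition~\ref{prop:y} as a map $y\colon S^n\to\mathbf L$. It becomes null in $\mathbf G$ by Proposition~\ref{prop:gaussian}, and in $\mathbf M$ by Lemma~\ref{lem:monomial}. Choose a nullhomotopy in each. By Proposition~\ref{prop:square}, they give two nullhomotopies of the same map to $\mathbf Q$. Their difference is a class
\[
\xi\in\pi_{n+1}\mathbf Q=\QCA_{4k-2}.
\]

Let $\theta\in\pi^s_{4k-1}$ have odd order, and let $C=S^n\cup_\theta e^2$ be its cone. By \eqref{eq:pi1} we have $\theta y=0$, so $y$ extends to $\tilde y\colon C\to\mathbf L$. Using the two nullhomotopies, the composites of $\tilde y$ with the maps to $\mathbf G$ and to $\mathbf M$ factor through $C/S^n=S^2$. This gives classes $s\in\pi_2\mathbf G$ and $s'\in\pi_2\mathbf M$.

Their images in $\mathbf Q$ are two factorizations of one map $C\to\mathbf Q$. They differ by the composite of $\xi$ with the connecting map $S^2\to S^{n+1}$, which is $\pm\theta$. Lemmas~\ref{lem:kappa} and~\ref{lem:monomial} therefore give
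\begin{equation}\label{eq:bracket}
Z_\xi(\theta)=\pm\bigl(\mathrm{an}(s)-\mathrm{an}(s')\bigr)=\pm\kappa(s)\pmod\ZZ .
\end{equation}

A map from any spectrum to $\Sigma^2H\RR$ is the same as a homomorphism from its $\pi_2$ to $\RR$. So $\kappa$ is a map $\mathbf G\to\Sigma^2H\RR$. By Lemma~\ref{lem:kappa}, its restriction to $\mathbf L$ is $\pm\frac12\mathrm{ch}_1\circ\tau$, where $\mathrm{ch}_1$ is the degree-two component of the Chern character. Hence $\pm2\kappa(s)$ is the Chern character of $\tau\tilde y\in KU^0(C)$ on the top cell of $C$.

On the bottom cell, $\tau\tilde y$ is $\pm2^{8k-5}$ times the generator. By the definition of the $e$-invariant \cite[\S7]{Adams},
\[
2\kappa(s)\equiv\pm2^{8k-5}e(\theta)\pmod\ZZ .
\]
Both $Z_\xi(\theta)$ and $e(\theta)$ have odd order, so we may divide by two in \eqref{eq:bracket} and obtain $Z_\xi(\theta)=\pm2^{8k-6}e(\theta)$. The sign does not depend on $\theta$. Let $\xi_k$ represent whichever of $\pm\xi$ makes it positive.

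Finally, the odd part of the image of $J$ in $\pi^s_{4k-1}$ is cyclic of order $m_k$, and $e$ is injective on it \cite{Adams,Quillen}. Evaluating partition functions on a generator gives the required homomorphism to $\ZZ/m_k$.
\end{proof}

\begin{remark}
For $k=1$, the formula gives $Z_{\xi_1}$ order three on the odd part of $\pi_3^s=\ZZ/24$. This agrees with the framing anomaly $e^{2\pi ic/24}$ expected of the $E_8$ state, for which $c=8$.
\end{remark}

\section{QCA with Finite-Dimensional Sites}\label{sec:finite}

Fix an odd prime $p$. In finite dimensions, the cyclic permutation $\sigma$ of $H^{\otimes p}$ has trace $\dim H$, a nonzero rational number. We show that this forces the $\alpha$-family to act trivially.

\subsection{The Equivariant Theory}
Let $\sF_p$ be the following local theory. A type is a space $H^{\otimes p}$ with $H$ finite dimensional. The group $\sF_p(\Lambda)$ consists of the QCA that commute with the on-site action of $\sigma$. There are two natural functors: the tensor power $N$, given by $\alpha\mapsto\alpha^{\otimes p}$, and the forgetful functor $R$, which regards each mode as $p$ modes. They induce maps $N\colon\mathbf F\to\mathbf F_p$ and $R\colon\mathbf F_p\to\mathbf F$.

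The next lemma is the equivariant form of the one-dimensional index; compare \cite{GNVW,GSSC}.

\begin{lemma}\label{lem:torsionfree}
The group $\pi_0\mathbf F_p=\sF_p(\ZZ)^{\mathrm{ab}}$ has no $p$-torsion.
\end{lemma}

\begin{proof}
A matrix algebra $B$ with an action of $C_p$ has the form $\operatorname{End}(V)$, for a representation $V$ that is unique up to a character. If $\sigma$ has nonzero trace on $V$, put
\[
\chi(B)=\bigl(\dim V,\ \operatorname{Tr}(\sigma|V)\bigr)\in\QQ_{>0}\times\QQ(\zeta_p)^\times/\mu_p .
\]
This invariant is multiplicative. It determines $B$ up to equivariant isomorphism, because the other values of the character of $V$ are Galois conjugates of $\operatorname{Tr}(\sigma|V)$. Its target has no $p$-torsion, because the roots of unity in $\QQ(\zeta_p)$ are $\pm\mu_p$.

Let $\alpha\in\sF_p(\ZZ)$ have spread $r$. By \cite[\S2.3]{JY},
\[
\alpha(\SA(\ZZ_{\leq0}))=\SA(\ZZ_{\leq-r})\otimes B
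\]
for a matrix subalgebra $B\subseteq\SA((-r,r])$. This subalgebra is invariant. The trace of $\sigma$ for $B$ is nonzero, since it is a factor of the trace for $\SA((-r,r])$. Put $\operatorname{ind}\alpha=\chi(B)/\chi(\SA((-r,0]))$.

Enlarging $r$ or moving the cut multiplies numerator and denominator by the same factor. Applying a second automorphism to the displayed equation then shows that $\operatorname{ind}$ is a homomorphism.

If $\operatorname{ind}\alpha=1$, then $B$ is equivariantly isomorphic to $\SA((-r,0])$, and the same holds for their commutants in $\SA((-r,r])$. So one equivariant gate turns $\alpha$ into a product of automorphisms of the two half-lines, and $[\alpha]=0$. Thus $\operatorname{ind}$ is injective on the abelianization.
\end{proof}

The on-site shift $\sigma$ is a monoidal natural automorphism, of order $p$, of the identity functor on each groupoid of $\sF_p$. It therefore defines an action
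\[
\mathrm{act}\colon\mathbf F_p\wedge BC_{p+}\longrightarrow\mathbf F_p
\]
of the topological group $BC_p$. Let $M=S^1\cup_pe^2$ be the suspension spectrum of the $2$-skeleton of $BC_p$. It maps to the reduced summand of $\Sigma^\infty BC_{p+}$.

\begin{lemma}\label{lem:moore}
The anomaly vanishes on the image of $R\circ\mathrm{act}\colon\pi_2(\mathbf F_p\wedge M)\to\pi_2\mathbf F$.
\end{lemma}

\begin{proof}
The cells of $M$ give an exact sequence
\[
\pi_1\mathbf F_p\longrightarrow\pi_2(\mathbf F_p\wedge M)\longrightarrow\pi_0\mathbf F_p\xrightarrow{\ p\ }\pi_0\mathbf F_p .
\]
By Lemma~\ref{lem:torsionfree}, the first map is onto. An element of $\pi_1\mathbf F_p$ is the class of a projective unitary $h$ on a finite system that commutes with $\sigma$. Its image in $\pi_2\mathbf F$ is the class of the torus given by the commuting pair $(h,\sigma)$. The anomaly of this torus is the scalar $c$ with $\tilde h\sigma\tilde h^{-1}=c\,\sigma$, for a unitary lift $\tilde h$. Since $\operatorname{Tr}\sigma\neq0$, we have $c=1$.
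\end{proof}

\subsection{The $\alpha$-Family}
Let $\tr\colon\Sigma^\infty BC_{p+}\to S^0$ be the transfer. Write
\[
w\colon BC_{p+}\wedge M\longrightarrow\Sigma^\infty BC_{p+}\xrightarrow{\ \tr\ }S^0,
\]
where the first map comes from the multiplication of $BC_p$.

\begin{lemma}\label{lem:alpha}
Every $a_j$ factors through $w$.
\end{lemma}

\begin{proof}
The source of $w$ is $p$-local with cells in positive dimensions, and so is the reduced summand $\Sigma^\infty BC_p$. The first positive stem with $p$-torsion is $2p-3$. So for both spectra the Hurewicz map is an isomorphism in degree $2p-3$.

Let $c$ generate $H^2(BC_p;\ZZ)$, and let $c'$ be its restriction to $M$. Multiplication pulls $c^{p-1}$ back to $(p-1)c^{p-2}c'\neq0$. It is therefore onto in $H_{2p-3}$, and hence in $\pi_{2p-3}$. By the Kahn--Priddy theorem \cite{KP}, the transfer maps $\pi^s_{2p-3}(BC_p)$ onto the $p$-torsion of $\pi^s_{2p-3}$. So $a_1=wu$ for some $u\colon S^{2p-3}\to BC_{p+}\wedge M$.

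The identity of $M$ has order $p$, so $u$ extends to a map $\bar u$ on the Moore spectrum $S^{2p-3}/p$. The extension $w\bar u$ of $a_1$ is the only one, since $\pi^s_{2p-2}$ has no $p$-torsion. By its definition in \cite[\S12]{Adams}, $a_j$ is the composite of this extension with $j-1$ iterates of the Adams self-map and the inclusion of the bottom cell.
\end{proof}

\thmC*

\begin{proof}
The functor $RN$ takes $p$ copies of a system, and $C_p$ permutes them cyclically. This is the action of the free $C_p$-set on a symmetric monoidal groupoid, and it is natural in the lattice. By the Barratt--Priddy--Quillen theorem,
\[
R\circ\mathrm{act}\circ(N\wedge\id)=\id\wedge\tr\colon\ \mathbf F\wedge BC_{p+}\longrightarrow\mathbf F .
\]
Since the action is associative, $\id\wedge w$ factors as
\[
\mathbf F\wedge BC_{p+}\wedge M\longrightarrow\mathbf F_p\wedge M\xrightarrow{\ R\circ\mathrm{act}\ }\mathbf F .
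\]
By Lemma~\ref{lem:alpha}, $a_j\cdot[\alpha]\in\pi_2\mathbf F$ lies in the image of $\id\wedge w$. Its anomaly vanishes by Lemma~\ref{lem:moore}.
\end{proof}

\appendix
\section{Approximating Evolutions by Circuits}\label{sec:LR}

The following is a form of the block decomposition of Haah, Hastings, Kothari and Low \cite{HHKL}. We include the argument because we need the dependence on the interaction to be local.

\begin{lemma}\label{lem:LR}
There is a constant $C$, depending only on $d$, with the following property. To each almost local interaction $\Phi$ and each integer $L\geq1$ one can attach a circuit $c_L(\Phi)$ such that:
\begin{enumerate}
\item $c_L(\Phi)$ has spread at most $CL$;
\item $c_L(\Phi)(a)$ depends only on the terms of $\Phi$ within distance $CL$ of the support of $a$, and equals $a$ if there are none;
\item for each $C'$, we have $\|c_L(\Phi)(a)-\beta^\Phi(a)\|=O(L^{-\infty})\|a\|$, uniformly over all $a$ supported in a cube of side $C'L$.
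\end{enumerate}
\end{lemma}

\begin{proof}
We use the Lieb--Robinson bound in the following form \cite[\S3]{NSY}. If $b$ is supported in $Y$, then restricting the interaction to the $r$-neighborhood of $Y$ changes the evolution of $b$ by at most $|Y|\,O(r^{-\infty})\|b\|$. The constants are uniform over all subfamilies of the terms of $\Phi$.

Tile $\ZZ^d$ by cubes of side $L$, and color them by their coordinates modulo $7$. Assign each term of diameter at most $L$ to the cube containing the lexicographically first point of its support. Add the terms one color at a time, and add the terms of larger diameter last.

If $\Phi=\Phi'+\Phi''$, then $\beta_t^\Phi=\gamma_t\beta_t^{\Phi'}$, where $\gamma_t$ is generated by $\beta_t^{\Phi'}(\Phi''(t))$. This writes $\beta^\Phi$ as a product of $7^d+1$ automorphisms. The factor belonging to a color is generated by $\sum_B\beta_t^{\Phi'}(H_B(t))$. Here $B$ runs over the cubes of that color, $H_B$ is the sum of the terms assigned to $B$, and $\Phi'$ consists of the terms of the earlier colors.

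In the summand for $B$, restrict $\Phi'$ to the $3L$-neighborhood of $B$. These neighborhoods are disjoint, so the modified generator produces a single layer of gates. Let $c_L(\Phi)$ be the product of these $7^d$ layers. Properties (1) and (2) are clear.

The modification changes each summand by an operator of norm $O(L^{-\infty})$. For $r\geq3L$, this operator lies within $O(r^{-\infty})$ of one supported in the $r$-neighborhood of $B$. Its commutators with an operator $a$ supported in a cube of side $O(L)$ therefore sum, over $B$, to $O(L^{-\infty})\|a\|$. By Duhamel's formula, each layer agrees with the corresponding factor on $a$ to this accuracy. The terms of diameter greater than $L$ have total weight $O(L^{-\infty})$ at each site, so the last factor agrees with the identity to the same accuracy. Summing these finitely many errors gives (3).
\end{proof}

\end{document}
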